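\documentclass[11pt]{amsart}
\usepackage{amssymb,tikz}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\pa}{\partial}
\newcommand{\id}{\operatorname{id}}
\numberwithin{equation}{section}

\title{The exact Lagrangian fillings of Legendrian $(2,n)$-torus links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the exact Lagrangian fillings of the positive Legendrian $(2,n)$-torus link with maximal Thurston--Bennequin invariant. Up to Hamiltonian isotopy there are exactly $\frac1{n+1}\binom{2n}{n}$ of them, namely those constructed by Ekholm, Honda, and K\'alm\'an. This answers a question of theirs and proves the type $A$ case of the ADE conjecture of Casals. The proof uses foliations by holomorphic spheres to attach a dimer configuration to an arbitrary filling. The dimer configuration shows where the filling can be cut into fillings of smaller torus links.
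\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine all exact Lagrangian fillings of the Legendrian $(2,n)$-torus links studied by Ekholm, Honda, and K\'alm\'an in \cite{EHK}.

\subsection{Preliminaries}

Let $\omega$ be the standard symplectic form on $\C^2$ and let $\lambda_0$ be its radial primitive, which induces the standard contact structure on $S^3$.

\begin{defn}
An \emph{exact Lagrangian filling} of a Legendrian link $\Lambda\subset S^3$ is an orientable properly embedded surface $L\subset\C^2$ such that $\lambda_0|_L$ has a compactly supported primitive and $L$ agrees with the cone over $\Lambda$ outside a compact set. We write $f(\Lambda)$ for the number of fillings up to compactly supported Hamiltonian isotopy.
\end{defn}

\begin{rmk}
The fillings in \cite{EHK} lie in the symplectization of $\R^3$, which is the complement of a closed ray in $\C^2$. Both settings give the same count. Indeed, a generic filling misses the ray. If two such fillings are Hamiltonian isotopic in $\C^2$, conjugate the isotopy by a Hamiltonian diffeomorphism which is supported near the ray and slides the ray out of the support of the isotopy.
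\end{rmk}

For $n\ge1$, let $\Lambda_n$ be the positive Legendrian $(2,n)$-torus link with maximal Thurston--Bennequin invariant. Oriented as the closure of a $2$-braid, it has $tb(\Lambda_n)=n-2$. Let $C_n=\frac1{n+1}\binom{2n}n$ be the $n$th Catalan number.

\subsection{Main results}

For each permutation $\sigma\in S_n$, a filling $L_\sigma$ of $\Lambda_n$ is constructed in \cite[Section 8.1]{EHK} by resolving the $n$ crossings of the braid in the order $\sigma$. These fillings fall into at most $C_n$ classes, and \cite[Theorem 1.6]{EHK} distinguishes roughly $2^{n+1}/3$ of them. Pan \cite[Theorem 1.1]{Pan} showed that the $C_n$ fillings are pairwise non-isotopic through exact Lagrangians. The bound $f(\Lambda_n)\ge C_n$ was also obtained by Shende, Treumann, Williams, and Zaslow \cite{STWZ}.

It is asked in \cite[Section 8.1]{EHK} whether there are other fillings. Casals and Gao \cite{CG}, who showed that most positive torus links have infinitely many fillings, conjectured that $f(\Lambda_n)=C_n$. This is the type $A$ case of the ADE conjecture of Casals; see \cite[Conjecture 5.1]{Ca1} and \cite[Conjecture B]{Ca2}. The case $n=1$ is the theorem of Eliashberg and Polterovich \cite{EP}. The case $n=2$ is due to Thomson \cite{Th}, who built on work of Dimitroglou Rizell \cite{DR}. To our knowledge, $f(\Lambda_n)$ was not known to be finite for any $n\geq3$. We prove the conjecture for all $n$.

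\begin{thm}\label{thm:main}
For every $n\ge1$ we have $f(\Lambda_n)=C_n$. Every exact Lagrangian filling of $\Lambda_n$ is Hamiltonian isotopic, with compact support, to one of the fillings $L_\sigma$.
\end{thm}

\begin{cor}
Every exact Lagrangian filling of $\Lambda_n$ is decomposable. The right-handed trefoil $\Lambda_3$ has exactly five exact Lagrangian fillings.
\end{cor}

The new ingredient is the following inequality, proved in Section~\ref{sec:cut}. We write $f_n=f(\Lambda_n)$ and $f_0=1$.

\begin{thm}\label{thm:rec}
For $n\ge2$ we have $f_n\le\sum_{k=0}^{n-1}f_kf_{n-1-k}$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A filling of the unknot $\Lambda_1$ is a disk \cite{Cha}, so $f_1=1$ by \cite{EP}. Theorem~\ref{thm:rec} and the Catalan recursion give $f_n\le C_n$. By \cite{Pan} the $L_\sigma$ represent $C_n$ different classes, and hence all of them.
\end{proof}

\subsection{Method of proof}

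We put the end of a filling $L$ in a position where it lies over three rays of one coordinate plane, and we stretch the neck along $L$. Exactness forces every leaf of a holomorphic foliation that meets $L$ to pass close to two of the three rays. This determines the shape of $L$ relative to the foliation. The same argument with the coordinates exchanged produces a symplectic plane which is disjoint from $L$ and transverse to the leaves. This plane defines a dimer configuration on a ladder with $n$ rungs, and exactly one rung is occupied. Inflating along the plane and at most two leaves preserves the exactness of $L$, and creates enough room to cut $L$ on either side of that rung.

Several of the tools are borrowed. Straightening a hypersurface foliated by symplectic surfaces goes back to \cite{EP}; see also \cite{CD}. Neck stretching of foliations along a Lagrangian is the method of \cite{DGI,DR,Th}, and inflation is due to Lalonde and McDuff \cite{LM}. Our diagrams are a Legendrian version of grid diagrams and of Dynnikov's three-page presentations \cite{Dy}. Lagrangian surfaces are built from grid diagrams in \cite{BGL}.

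\medskip\noindent
\emph{Outline of the paper.} Section~\ref{sec:ends} replaces conical ends by product ends. Section~\ref{sec:fol} contains the holomorphic curve arguments. The dimer configuration is constructed in Section~\ref{sec:dimer}. In Section~\ref{sec:cut} we cut the filling and prove Theorem~\ref{thm:rec}.

\section{Lagrangians with product ends}\label{sec:ends}

In this section we set up a model for fillings which is adapted to the splitting $\C^2=\C_w\times\C_z$. A \emph{ray} is a half-line starting at the origin. A \emph{line} is a properly embedded copy of $\R$ in a plane which agrees with two rays outside a compact set. We write $K=\{w=0\}$.

\subsection{Diagrams and ends}

\begin{defn}
A \emph{diagram} $\Gamma$ consists of finitely many distinct rays in $\C_z$, called \emph{legs}, and a finite set of \emph{strands}. Each strand joins two different legs and is assigned a ray in $\C_w$, called its \emph{page}. Each leg belongs to exactly two strands, and these have different pages. Two strands with the same page have non-interlaced legs.
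\end{defn}

For each strand $s$, with page $P_s$, choose a line $c_s\subset\C_z$ joining its legs, so that lines with the same page are disjoint. For each leg $l$ choose a line $\beta_l\subset\C_w$ joining the pages of its two strands. For large $R$ the union
\[
E=\bigcup_s\,(P_s\times c_s)\cap\{|w|\ge R\}\ \cup\ \bigcup_l\,(\beta_l\times l)\cap\{|z|\ge R\}
\]
is an embedded Lagrangian surface. An \emph{end of type $\Gamma$} is such an $E$, considered up to compact sets, together with a primitive of $\lambda_0|_E$.

\begin{defn}
Let $\LL(\Gamma)$ be the set of orientable properly embedded exact Lagrangians in $\C^2$ which agree with an end of type $\Gamma$ outside a compact set. An \emph{isotopy} is a smooth path in $\LL(\Gamma)$ along which $R$ can be chosen uniformly.
\end{defn}

A primitive on $L$ is understood to be chosen; this does not affect isotopy classes. Only the cyclic orders of the legs and of the pages matter, since we may apply area-preserving maps of the two planes which are homogeneous at infinity.

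A Hamiltonian $G$ is \emph{admissible} if:
\begin{itemize}
\item $G$ and $dG$ are bounded;
\item for large $|w|$, $G$ depends only on $(\arg w,z)$, and only on $z$ in a sector around each page;
\item for large $|z|$, $G$ vanishes in a sector around each leg.
\end{itemize}
Its flow preserves $\LL(\Gamma)$ and does not change the lines $\beta_l$. We call $G$ \emph{$K$-admissible} if in addition it depends only on $z$ near $K$. Its flow then preserves $K$.

\begin{prop}\label{prop:ends}
\begin{enumerate}
\item The space of ends of type $\Gamma$ is weakly contractible. The same holds if some of the lines $\beta_l$ are prescribed.
\item Every path of ends starting at the end of $L\in\LL(\Gamma)$ is covered by an isotopy of $L$. If $L$ and the path are disjoint from $K$, so is the isotopy.
\item If $L_0$ and $L_1$ are isotopic, then every path between their ends is covered by an isotopy from $L_0$ to $L_1$.
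\item There is a Legendrian link $\Lambda_\Gamma$, smoothly isotopic to the intersection of $E$ with a large sphere, such that $\LL(\Gamma)$ has $f(\Lambda_\Gamma)$ isotopy classes.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Systems of disjoint lines with prescribed ends form a weakly contractible space. Exactness imposes one condition for each component of $E$, namely the vanishing of a sum of signed areas. In a compact family we can restore it by adding a bump of the required signed area to one line $c_s$ of each component, far out along a leg. The primitives form an affine space.

(2) The velocity of a path of ends is given by a function on $E_t$. It depends only on $z$ along $P_s\times c_s$ and only on $w$ along $\beta_l\times l$. Extend it to a function with bounded gradient which is supported in a thin neighborhood of $E_t$, and apply the Hamiltonian flow to $L$.

(3) The construction in (2) works with parameters, so homotopies of paths also lift. Now use (1).

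(4) By (1)--(3) we may fix the end $E$ and its primitive. An isotopy is then the same as a compactly supported Hamiltonian isotopy. Extend the primitive to a function $g$ on $\C^2$ with bounded gradient. The Liouville fields of the forms $\lambda_0-t\,dg$, $t\in[0,1]$, are complete and transverse to all large spheres. The one for $t=1$ is tangent to $E$. By \cite[Proposition 11.8]{CE} there is a symplectomorphism of $\C^2$ which pulls $\lambda_0-dg$ back to $\lambda_0$ outside a compact set. It pulls $E$ back to the cone over a Legendrian link $\Lambda_\Gamma$.
\end{proof}

We can \emph{separate} strands with a common page by giving them distinct nearby pages, in any order. Let $\Gamma^{\rm sep}$ be the resulting diagram. Given $L\in\LL(\Gamma)$, we bend the first factor of each $P_s\times c_s$ toward its new page in a region where $|w|$ is large. This gives an element of $\LL(\Gamma^{\rm sep})$.

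\begin{lemma}\label{lem:sep}
Bending induces a bijection between the isotopy classes in $\LL(\Gamma)$ and in $\LL(\Gamma^{\rm sep})$.
\end{lemma}

\begin{proof}
Consider an element of $\LL(\Gamma^{\rm sep})$ whose lines $c_s$ are disjoint as required by $\Gamma$. It can be bent back, and bending back and forth does not change the isotopy class. By Proposition~\ref{prop:ends}, every class contains such an element, and two isotopic such elements are joined by an isotopy of such elements.
\end{proof}

\subsection{A diagram for $\Lambda_n$}

Cut the circle of directions in $\C_w$ at a point which is not a page, and regard $\arg w$ as a height. Draw the legs as points on a circle and the strands as chords, with the higher page crossing over the lower one. This is a link diagram of $\Lambda_\Gamma$, because the orientation of $\pa D^2_w\times D^2_z\subset\pa(D^2_w\times D^2_z)$ is given by $(\operatorname{Re}z,\operatorname{Im}z,\arg w)$. Call a leg \emph{twisted} if the link turns left there while rising, or turns right while descending.

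\begin{lemma}\label{lem:tb}
$tb(\Lambda_\Gamma)$ is the writhe of this diagram minus the number of twisted legs.
\end{lemma}

\begin{proof}
The Hopf vector field pairs nontrivially under $\omega$ with the outward vector field of $E$, so it defines the contact framing. Along a strand it points upward, which is the blackboard framing. At a leg the link makes a U-turn in a vertical plane, and the Hopf field points to the counterclockwise side of that plane. When we tilt the U-turn to match the diagram, this side becomes the upper side if the leg is untwisted and the lower side if it is twisted. Thus each twisted leg contributes the same full twist. The sign is $-1$, as one sees from $E=\R\times\R$. Its diagram has no crossings and one twisted leg, and its $tb$ is $-1$.
\end{proof}

\begin{defn}
The diagram $\Gamma_n$ has legs $T_0,\dots,T_n$ in the upper half-plane and $B_0,\dots,B_n$ in the lower half-plane, both numbered from left to right. Its pages $P_a,P_d,P_r$ have arguments $0,\frac{2\pi}3,\frac{4\pi}3$. Its strands are, for $0\le j<n$,
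\[
a_j=B_jT_{j+1}\text{ on }P_a,\qquad d_j=T_jB_{j+1}\text{ on }P_d,\qquad
r_+=T_0T_n,\ r_-=B_0B_n\text{ on }P_r.
\]
See Figure~\ref{fig}. The diagram $\Gamma_n'$ is obtained from $\Gamma_n$ as follows. Add two legs $T',B'$ so that $T_n,T',B',B_n$ are consecutive in clockwise order. Replace $r_+,r_-$ by $T_0T'$, $B_0B'$. Finally add strands $T_nT'$ on $P_d$ and $B_nB'$ on $P_a$.
\end{defn}

\begin{figure}[ht]
\begin{tikzpicture}[scale=1.1]
\draw[gray] (0,0) circle (1.5);
\foreach \j in {0,1,2,3}{
 \node at ({150-40*\j}:1.8) {\small $T_{\j}$};
 \node at ({-150+40*\j}:1.8) {\small $B_{\j}$};}
\foreach \j in {0,1,2}{
 \draw[dashed] ({-150+40*\j}:1.5)--({110-40*\j}:1.5);
 \draw ({150-40*\j}:1.5)--({-110+40*\j}:1.5);}
\draw[very thick] (150:1.5)--(30:1.5) (-150:1.5)--(-30:1.5);
\begin{scope}[shift={(3,0)},scale=1.3]
\draw (0,0)--(3,0) (.5,.87)--(2.5,.87) (.5,-.87)--(2.5,-.87);
\foreach \j in {0,1,2}{
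 \draw (\j,0)--(\j+.5,.87)--(\j+1,0)--(\j+.5,-.87)--cycle;
 \node at (\j+.5,1.05) {\small $t_{\j}$};
 \node at (\j+.5,-1.05) {\small $b_{\j}$};}
\foreach \j in {0,1,2,3}{\node[fill=white,inner sep=1pt] at (\j,0) {\small $h_{\j}$};}
\end{scope}
\end{tikzpicture}
\caption{The diagram $\Gamma_3$, with the $a_j$ dashed and $r_\pm$ thick, and the graph $\Delta$ for $n=3$.}\label{fig}
\end{figure}

We orient the strands $a_j,d_j$ to the right and $r_\pm$ to the left.

\begin{lemma}\label{lem:type}
The links $\Lambda_{\Gamma_n}$ and $\Lambda_{\Gamma_n'}$ are Legendrian isotopic to $\Lambda_n$. Every $L\in\LL(\Gamma_n)$ is connected, has $b_1(L)=n-1$, and can be oriented compatibly with the strands.
\end{lemma}

\begin{proof}
The strand $d_j$ crosses over $a_j$ positively, and $r_\pm$ lie above everything else. So both links are closures of the positive $2$-braid with $n$ crossings. The signs of the crossings on $r_+\cup r_-$ add up to zero. The twisted legs are $B_0,T_n$ for $\Gamma_n$ and $B_0,B'$ for $\Gamma_n'$. Hence $tb=n-2$ in both cases.

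For odd $n$ this is maximal, and it determines the Legendrian knot \cite{EF,EH}. For even $n$ it forces both components to be unknots with $tb=-1$ and rotation number $0$. These invariants determine the Legendrian link by \cite[Theorem 1]{DG}.

The surface $L$ has no closed component \cite{Gr}. For even $n$ the two boundary components have nonzero linking number, so $L$ is connected in all cases. With the boundary orientation we have $\chi(L)=-tb$ \cite{Cha}. For even $n$ the other relative orientation of the components would give $\chi(L)=n+2$, which is impossible.
\end{proof}

\subsection{Labels}\label{sub:labels}

Fix lines $c_s$ for $\Gamma_n$, where $n\ge2$. For a point $z$ off the relevant lines, let $i_a(z)$ and $i_d(z)$ be the numbers of $a$-strands and of $d$-strands to its left. Let $i_r(z)$ be $1$, $0$, or $-1$ according as $z$ is above, between, or below $r_\pm$. A \emph{label} is a triple of values $(i_a,i_d,i_r)$ such that $i_d-i_a=i_r$. The labels are
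\[
t_j=(j,j+1,1),\quad b_j=(j+1,j,-1)\quad(0\le j<n),\qquad h_j=(j,j,0)\quad(0\le j\le n).
\]
Join two labels by an edge if they agree in one coordinate and differ by $1$ in the other two. This gives the triangulated disk $\Delta$ of Figure~\ref{fig}, with interior vertices $h_1,\dots,h_{n-1}$.

Each edge \emph{carries} the two strands which separate its endpoints:
\begin{gather*}
h_jh_{j+1}:\ a_j,d_j;\qquad t_jh_j:\ d_j,r_+;\qquad t_jh_{j+1}:\ a_j,r_+;\\
b_jh_j:\ a_j,r_-;\qquad b_jh_{j+1}:\ d_j,r_-;\qquad t_{j-1}t_j:\ a_{j-1},d_j;\qquad b_{j-1}b_j:\ d_{j-1},a_j.
\end{gather*}
Different edges carry different pairs. The boundary edges of $\Delta$ correspond to the legs. The boundary vertices are the labels of the sectors between consecutive legs.

\section{Holomorphic foliations}\label{sec:fol}

Throughout this section $n\geq2$ and $L\in\LL(\Gamma_n)$. A \emph{window} for $L$ is a closed disk $U\subset\C_z$ such that, over a slightly larger disk, $L$ is a product $\beta\times I$ of a line $\beta\subset\C_w$ and an arc $I$ through the center of $U$. We call $\beta$ the \emph{slit} of the window.

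We fix a possibly empty set of disjoint windows, whose slits join the pairs of strands carried by distinct interior edges of $\Delta$. We also fix $R$ such that the windows lie in $\{|z|<R-1\}$ and $L$ agrees with its end outside $\{|w|,|z|<R-1\}$. If $L\cap K=\varnothing$, we fix $\delta>0$ such that $L$ misses $\{|w|\le2\delta\}$.

\subsection{The branched cover}

Embed $\{|w|\le R+3\}$ symplectically in a sphere $S$, and pick a point $\infty\in S$ outside this disk. Let $O=S-\{|w|<R\}$. Let $w_a,w_d,w_r$ be the points with $|w|=R+2$ on the three pages. The truncated surface $L^\flat=L\cap\{|w|\le R+2\}$ has its boundary on the planes $\{w_P\}\times\C$, $P\in\{a,d,r\}$. We identify its boundary components with the strands.

Let $\hat S\to S$ be the cover with deck group $V=(\Z/2)^2$ branched at $w_a,w_d,w_r$. Then $\hat S$ is a sphere. We use the local model $(r,\theta)\mapsto(r/\sqrt2,2\theta)$ at the branch points, so that the area form lifts to a smooth area form. The preimage $M\subset\hat S\times\C$ of $L^\flat$ is a smooth Lagrangian surface without boundary. It consists of four copies of $L^\flat$ glued by reflections along the strands.

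Let $Z\subset\hat S\times\C$ be the preimage of the union of the sets $\{w\in O\}$, $\{|z|\ge R\}$, and $\{z\in U\}$ for all windows $U$, together with $\{|w|\le\delta\}$ if $L\cap K=\varnothing$. Near $Z$, the surface $M$ is locally a product of two curves.

\begin{lemma}\label{lem:metric}
There is a complete $V$-invariant metric of nonpositive curvature on $M$ which is a flat product near $Z$. If there are no windows, we may also assume the following. There is a compact surface with corners $L_0\subset L^\flat$, bounded by curves parallel to the strands and to the $\beta_l$, such that the metric is a flat product outside $L_0$ and is negatively curved in the interior of $L_0$.
\end{lemma}

\begin{proof}
The slits and the arcs $\beta_l$ are disjoint and join different pairs of strands. Extend them to a system of disjoint arcs which cuts the compact part of $L^\flat$ into hexagons, whose sides alternate between arcs and pieces of strands. Build each hexagon from six squares around a cone point of angle $3\pi$, and smooth the cone point with nonpositive curvature. Attach flat collars and flat half-strips. A diffeomorphism of $L^\flat$ matches the flat strips with the given product structures. This gives a metric $g_0$, which we extend to $M$ by reflection.

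For the second statement, let $L_0$ be the union of the hexagons. Choose $h\ge0$ on $L_0$ which vanishes exactly on $\pa L_0$, is a product of flat coordinates near the corners, and has all its other critical points where $g_0$ is negatively curved. For large $C$ the function $\varphi=e^{-C/h}$ is flat along $\pa L_0$, and it is strictly subharmonic at the interior points where $g_0$ is flat. The metric $e^{2\epsilon\varphi}g_0$ then works for small $\epsilon>0$.
\end{proof}

On $T^*M$ let $\lambda=p\,dq$ and $\alpha=\lambda/|p|$. Choose a positive function $\rho$ which is constant near $0$ and satisfies $\rho(r)=r$ for $r\ge1$. As in \cite{DGI}, let $J_M$ map the horizontal lift of a vector to $-\rho(|p|)$ times its vertical lift. Then:
\begin{itemize}
\item $J_M$ is compatible with $d\lambda$, and it is cylindrical for $|p|\ge1$;
\item $d|p|\circ J_M=-\rho(|p|)\alpha$, and $d\alpha\geq 0$ on complex lines;
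\item the map $p\mapsto-p$ is antiholomorphic;
\item $J_M$ preserves both factors where the metric is a flat product.
\end{itemize}

Fix a $V$-equivariant Weinstein neighborhood $\hat N\cong\{|p|<\epsilon\}$ of $M$ which is a product of charts near $Z$. We take it so thin that it misses the preimages of $\{w=\infty\}$ and of $\{|w|\le\delta\}$, and that each window contains points on both sides of $I$ over which $\hat N$ is empty. Given $\tau>0$, we rescale $p$ so that $\hat N=\{|p|<\tau\}$ and $\omega=\frac\epsilon\tau d\lambda$. Put $\hat N_s=\{|p|\le s\}$ for $s<\tau$, and let $N,N_s\subset S\times\C$ be the quotients by $V$.

Let $\JJ$ be the contractible space of $V$-invariant compatible almost complex structures on $\hat S\times\C$ which preserve both factors along $Z$. Let $\JJ_\tau\subset\JJ$ be the nonempty subset of those which agree with $J_M$ on $\hat N$.

By \cite{Gr,Mc1}, for $J\in\JJ$ the $J$-holomorphic spheres in the class $[\hat S\times\mathrm{pt}]$ are the fibers of a smooth fibration, which depends smoothly on $J$. There is no bubbling because this class generates $\pi_2$. There is no escape to infinity because the spheres $\hat S\times\{z\}$ with $|z|\ge R$ are fibers. Each fiber $\hat F$ passes through a fixed point of each involution in $V$, and so it is $V$-invariant. We call the quotient sphere $F\subset S\times\C$ a \emph{fiber} as well.

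By positivity of intersections, $F$ is a graph over $O$, and also over $\{|w|\le\delta\}$ if $L\cap K=\varnothing$. Let $F_x$ be the fiber through $(\infty,x)$, and define $\pi\colon S\times\C\to\C$ by $\pi(F_x)=x$. If $|x|\ge R$ or $x$ lies in a window, then $F_x=S\times\{x\}$.

The fiber $F_x$ has three \emph{marked points} $(w_P,z_P(x))$, and each $z_P\colon\C\to\C$ is a diffeomorphism. A marked point lies in $N$ exactly when $z_P(x)$ is in a thin tubular neighborhood of a strand on the page $P$. We then say that it is \emph{near} that strand.

\subsection{Consequences of exactness}

Let $J\in\JJ_\tau$. We call $s\in(0,\tau)$ \emph{regular} for $F$ if it is a regular value of $|p|$ on $\hat F$ and is not attained at a marked point. The next lemma is a version of \cite[Lemma 7.2]{AS}.

\begin{lemma}\label{lem:disks}
If $s$ is regular for $F$, then every component of $F\cap N_s$ is a disk.
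\end{lemma}

\begin{proof}
Let $\hat\lambda$ be a $V$-invariant primitive of $\omega$ on the complement of the preimage of $\{w=\infty\}$. It is exact on $M$ because $L$ is exact. Hence $\hat\lambda-\frac\epsilon\tau\lambda$ is exact on $\hat N$. Suppose that a component $Y$ of the closure of $\hat F-\hat N_s$ misses the preimage of $\{w=\infty\}$. The form $\lambda$ is positive on $\pa(\hat F\cap\hat N_s)$, and $\pa Y$ has the opposite orientation. Therefore
\[
0<\int_Y\omega=\frac\epsilon\tau\int_{\pa Y}\lambda<0,
\]
a contradiction. Since $F$ meets $\{w=\infty\}$ only once, $F-N_s$ is connected. As $F$ is a sphere, the lemma follows.
\end{proof}

The action $\int_{\pa(\hat F\cap\hat N_s)}\alpha$ is nondecreasing in $s$. Letting $s\to\tau$ and using Stokes' theorem, we see that it is at most $A=\operatorname{area}(\hat S)/\epsilon$. So the curves $\hat F\cap\hat N_s\subset T^*M$ have Hofer energy at most $A$, independently of $\tau$ and $J$. Moreover $|d\log|p||^2\,d\mathrm{area}=d\log|p|\wedge\alpha$ on these curves where $|p|\ge1$. This gives the first of the following two estimates.
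\begin{enumerate}
\item[(E1)] For $1\le s<\sigma<\tau$, the function on $\hat F\cap\hat N_\sigma$ which equals $0$ for $|p|\le s$ and $\log(|p|/s)/\log(\sigma/s)$ for $|p|\geq s$ has Dirichlet integral at most $A/\log(\sigma/s)$.
\item[(E2)] If $u$ maps a disk of radius $r$ holomorphically and injectively into $\hat F\cap\hat N$, then $r|du(0)|$ is bounded by a constant independent of $\tau$, $J$, and $F$. Here we use a metric on $T^*M$ which is cylindrical at infinity.
\end{enumerate}
If (E2) failed, rescaling would produce a nonconstant finite energy plane in $T^*M$ or in the symplectization of its unit sphere bundle. Such a plane yields a contractible closed Reeb orbit; see \cite{Ho} and \cite[Chapter 9]{We}. But $M$ has no contractible closed geodesics. The noncompactness of $M$ plays no role here, since the fibers with $|x|\ge R$ are explicit and the others lie over a compact part of $M$.

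\begin{lemma}\label{lem:two}
For each $s\geq1$ there is $s'>s$ with the following property, for all $\tau>s'$ and $J\in\JJ_\tau$. If $\sigma\ge s'$ is regular for $F$, then every component of $F\cap N_\sigma$ which meets $N_s$ contains at least two marked points.
\end{lemma}

\begin{proof}
A disk with at most one marked point is covered by disks in $\hat F$. So if the lemma fails, there are holomorphic embeddings $u_i$ of the unit disk with $u_i(0)\in\hat N_s$ and with boundary on $\{|p|=\sigma_i\}$, where $\sigma_i\to\infty$. Choose a path from $0$ to $u_i^{-1}\{|p|=s+1\}$ inside $u_i^{-1}(\hat N_{s+1})$. By (E2) its diameter is bounded below. Hence so is the Dirichlet integral of any function which is $0$ on the path and $1$ on the unit circle. This contradicts (E1).
\end{proof}

Let $s_1$ be the value of $s'$ for $s=1$, and put $N'=N_{s_1+1}$. From now on $\tau$ is larger than the value of $s'$ for $s=s_1+1$. A fiber has only three marked points, so at most one component can contain two of them. We obtain:
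\begin{enumerate}
\item[(F1)] $F\cap N_1$ is contained in a single component of $F\cap N'$. If it is nonempty, that component contains at least two marked points.
\item[(F2)] If $F$ meets $N'$, then at least two marked points of $F$ lie in $N$.
\end{enumerate}

For $x\notin\pi(L^\flat)$ put $\ell(x)=(i_a(z_a(x)),\,i_d(z_d(x)),\,i_r(z_r(x)))$.

\begin{lemma}\label{lem:label}
The triple $\ell(x)$ is a label, and it is locally constant on $\C-\pi(L^\flat)$.
\end{lemma}

\begin{proof}
Regard the functions $-i_a$, $i_d$, $-i_r$ as locally finite $2$-chains in the planes $\{w_P\}\times\C$. Their boundaries are the oriented strands. Subtracting them from $L^\flat$ gives a locally finite $2$-cycle, whose intersection number with $F_x$ does not depend on $x$. For $x\notin\pi(L^\flat)$ this number is $i_a-i_d+i_r$, and it vanishes for large $|x|$. Local constancy is clear.
\end{proof}

\begin{lemma}\label{lem:cross}
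Let $e$ be an interior edge of $\Delta$. Both endpoints of $e$ occur as values of $\ell$. There is a fiber $F_e$ which meets $L^\flat$, has two marked points near the two strands carried by $e$, and has its third marked point outside $N$.
\end{lemma}

\begin{proof}
Let $P$ be the page whose coordinate is constant along $e$. The labels with this value of $i_P$ form a segment in $\Delta$ between two boundary vertices. Order the segment, and let $\ell_-<\ell_+$ be the endpoints of $e$. Since $z_P$ is a diffeomorphism, there is a path $x(t)$ between the two corresponding sectors along which the marked point on $P$ stays outside $N$.

Let $t'$ be the supremum of the times at which $x(t)\notin\pi(L^\flat)$ and $\ell(x(t))\le\ell_-$. Then $x(t')\in\pi(L^\flat)$. Let $[t',t'']$ be the maximal interval starting at $t'$ which is mapped into $\pi(L^\flat)$. By (F2), the other two marked points lie in $N$ on this interval. So on a neighborhood of the interval each of them stays near a single strand. This neighborhood contains times with label at most $\ell_-$ and times with label at least $\ell_+$. These labels differ by at most $1$ in each coordinate. Hence they are $\ell_-$ and $\ell_+$, and the two strands are those carried by $e$. Take $F_e=F_{x(t')}$.
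\end{proof}

\subsection{Fibers which meet $L$ in an arc}

\begin{prop}\label{prop:arc}
Suppose that there are no windows and that $\tau$ is large. Then the fibers $F_e$ can be deformed, inside $N_1$ and through pairwise disjoint symplectic spheres which are graphs over $O$, to spheres $F_e'$ such that $F'_e\cap L^\flat$ is an embedded arc joining the two strands carried by $e$.
\end{prop}

\begin{proof}
Take $\tau_i\to\infty$ and $J_i\in\JJ_{\tau_i}$, and fix $e$. It suffices to prove the statement along a subsequence.

\smallskip\noindent\emph{Step 1: The limit.}
Choose a regular value $\sigma_i\in(\tau_i-1,\tau_i)$. The component of $F_e\cap N_{\sigma_i}$ which meets $L^\flat$ is a disk with exactly two marked points. Its preimage in $\hat F_e$ is an annulus
\[
u_i\colon[-T_i,T_i]\times S^1\to T^*M.
\]
The four preimages of the marked points are fixed by holomorphic involutions of the annulus, so they lie on the middle circle. They are mapped to $\hat N_{s_1+1}$ by (F1).

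Consider a path from one of them to the level $|p|=s_1+2$ inside $u_i^{-1}(\hat N_{s_1+2})$. By (E2) its diameter is at least a constant times $\min(T_i,1)$. If $T_i$ were bounded, this would contradict (E1) as in Lemma~\ref{lem:two}. So $T_i\to\infty$. By (E2), a subsequence converges in $C^\infty_{\rm loc}$ to a $V$-equivariant finite energy cylinder $u\colon\R\times S^1\to T^*M$.

\smallskip\noindent\emph{Step 2: The asymptotics.}
The middle circle covers an arc in $N$ between the two strands carried by $e$. A shortest arc in $L^\flat$ in its homotopy class is perpendicular to both strands. Its four copies form a closed geodesic $\gamma$ in $M$ which is freely homotopic to the middle circle. The two strands do not share a leg, so $\gamma$ enters the region of negative curvature. Hence $\gamma$ is the only closed geodesic in its free homotopy class, and it is hyperbolic with Morse index $0$.

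It follows that the punctures of $u$ are not removable and are asymptotic to the Reeb orbits $\gamma$ and $\gamma^{-1}$ \cite{Ho,HWZ}. In particular $u$ is proper. By (F1), for large $i$ all of $\hat F_e\cap\hat N_1$ is the image under $u_i$ of a subset of a fixed compact part of the cylinder. Thus $u$ meets the zero section.

By positivity of intersections, $u$ meets each plane $\{\hat w\}\times\C$ with $\hat w$ over $O$ at most once, and transversely, because this is true of the $u_i$. So $u$ is not multiply covered. Being a limit of embedded curves, it is embedded \cite{Mc2}. For the same reason the limits for different edges are disjoint.

\smallskip\noindent\emph{Step 3: The intersection with the zero section.}
Lift $u$ to $T^*M_\gamma$, where $M_\gamma$ is the annular cover of $M$ determined by $\gamma$. Let $\bar u$ be its image under $p\mapsto-p$. Let $u_\gamma$ be the holomorphic cylinder formed by the covectors along $\gamma$ which are dual to $T\gamma$. These three cylinders have the same asymptotic orbits. They have the same relative homology class, since $H_2(T^*M_\gamma)=0$.

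Siefring's intersection pairing \cite{Si} depends only on these data, and for curves with different images it is at least the number of intersection points. Both orbits are simple and have Conley--Zehnder index $0$ in the trivialization given by the conormal direction of $\gamma$. So the pairing equals the relative intersection number in that trivialization. Pushing $u_\gamma$ off itself in the conormal direction shows that this number is $0$.

Since $u$ and $\bar u$ meet on the zero section, they have the same image. Hence $p\mapsto-p$ induces an antiholomorphic involution of $\R\times S^1$ which exchanges the ends. Its fixed set $u^{-1}(M)$ is nonempty, and is therefore a circle $\{\mathrm{const}\}\times S^1$. By equivariance it is the middle circle. Its image in $L^\flat$ is an embedded arc between the two strands.

\smallskip\noindent\emph{Step 4: The deformation.}
For large $i$, near this circle, $u_i$ is the graph of a $C^1$-small section of the normal bundle of $u$. Cut this section off equivariantly, so that the surface coincides with $u$ near the circle. The deformation preserves the symplectic condition and transversality to the planes $\{\hat w\}\times\C$ over $O$. The resulting sphere meets $M$ only along the circle. The spheres for different edges stay disjoint.
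\end{proof}

\subsection{Straightening}

We now return from $S\times\C$ to $\C^2$. Choose a smooth map $\varpi\colon\C\to\{|w|\le R+1\}$ as follows.
\begin{itemize}
\item For $|w|\le R$ it is the identity, with one exception. If $L\cap K=\varnothing$, then on $\{|w|\le\delta\}$ it is a monotone radial map which is zero near $0$.
\item For $|w|\ge R$ it takes values in $O$, has Jacobian in $[0,1]$, and maps each page into itself. For large $|w|$ it depends only on $\arg w$ and is constant near each page.
\end{itemize}
Then $\varpi\times\id$ maps $L$ into $L^\flat$. For a fiber $F$, or a sphere as in Proposition~\ref{prop:arc}, put
\[
F^\sharp=(\varpi\times\id)^{-1}(F)\subset\C^2.
\]
This is a symplectic plane. Indeed, where $F$ is a graph $z=h(w)$ we have $1+\det Dh>0$, and we need $1+\det D\varpi\cdot\det Dh>0$. Over $O$ this holds because $0\le\det D\varpi\le1$. Near $w=0$ it holds because $J$ preserves both factors, so that $\det Dh\ge0$.

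If $F$ misses $L^\flat$, then $F^\sharp$ misses $L$. The plane $(F_e')^\sharp$ meets $L$ in a properly embedded arc.

\begin{lemma}\label{lem:straight}
Let $J\in\JJ$.
\begin{enumerate}
\item Let $F_1,\dots,F_m$ be distinct fibers $F_{x_1},\dots,F_{x_m}$, or deformations of them as in Proposition~\ref{prop:arc}. There is an admissible Hamiltonian isotopy which takes each $\C\times\{x_i\}$ to $F_i^\sharp$.
\item Let $\gamma\subset\C_z$ be a finite union of disjoint lines whose ends are not legs. There is an admissible Hamiltonian isotopy which takes $\C\times\{x\}$ to $F_x^\sharp$ for all $x\in\gamma$. Near a point of $\gamma$ in the interior of a window, it has the form $(w,z)\mapsto(h_t(w),z)$.
\end{enumerate}
If $L\cap K=\varnothing$, the Hamiltonians are $K$-admissible.
\end{lemma}

\begin{proof}
Join a product structure to $J$ by a path $J_t$ in $\JJ$.

We prove (2) first. Parametrize a component of $\gamma$ by $s\in\R$, and let $H_t$ be the union of the planes $F^\sharp_{\gamma(s)}$ for $J_t$. The characteristics of $H_t$ are transverse to these planes. For large $|w|$, in the coordinates $a=|w|^2/2$ and $\theta=\arg w$, the planes are graphs $z=\zeta(\theta,s)$. There the characteristics are directed by $\pa_s+\omega(\zeta_\theta,\zeta_s)\pa_a$, so they are complete.

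Following the characteristics from $s\ll0$ gives parametrizations $\iota_t\colon\C\times\R\to H_t$. They take $\C\times\{s\}$ to $F^\sharp_{\gamma(s)}$, and $\iota_t^*\omega$ is the area form of $\C$ for all $t$. Hence the $1$-form $\omega(\cdot,\pa_t\iota_t)$ restricts to a closed, and so exact, form on $H_t$. Thus there is a function $G_t$ near $H_t$, zero for $s\ll0$, whose Hamiltonian vector field along $H_t$ is $\pa_t\iota_t$.

The prescribed $1$-jet of $G_t$ along $H_t$ has the following properties.
\begin{itemize}
\item For large $|w|$ it is independent of $a$.
\item Where the planes have the form $z=\mathrm{const}$ for all $s$, it is the $1$-jet of a function of $z$. This is the case near the pages for large $|w|$, and near $K$ if $L\cap K=\varnothing$.
\item Over a window, and for $s\gg0$, we have $\iota_t(w,s)=(h_t(w),\gamma(s))$, and it is the $1$-jet of a function of $w$.
\end{itemize}
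Using a partition of unity, extend $G_t$ with these symmetries, and cut it off in a thin neighborhood of $H_t$. The result is admissible, and its flow takes $\iota_0$ to $\iota_t$.

For (1), the path $J_t$ followed by the deformation gives a family of disjoint symplectic planes. Parametrize them so that the velocity is $\omega$-orthogonal to the planes, and argue in the same way.
\end{proof}

\section{The dimer configuration of a filling}\label{sec:dimer}

In this section $n\ge2$. Consider a line $\beta\subset\C_w-\{0\}$ which runs from one of the pages $P_a,P_d,P_r$ to the next one in counterclockwise order. Since $\beta$ is embedded, $\int_\beta d\arg w$ is either $\frac{2\pi}3$ or $-\frac{4\pi}3$. We call $\beta$ \emph{short} in the first case and \emph{long} in the second. Equivalently, $\beta$ is short if the end of the third page lies on the same side of $\beta$ as $0$.

\subsection{A plane disjoint from the filling}

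\begin{prop}\label{prop:K}
Every $L\in\LL(\Gamma_n)$ is isotopic to a Lagrangian which is disjoint from $K$ and whose lines $\beta_l$ are all short.
\end{prop}

\begin{proof}
Write $a_n=r_-$ and $d_n=r_+$. Separate all the strands, so that their pages have the counterclockwise order
\[
a_n,\dots,a_1,a_0,d_0,d_1,\dots,d_n.
\]
For $1\le j\le n$, the leg $T_j$ joins $a_{j-1}$ to $d_j$, and $B_j$ joins $d_{j-1}$ to $a_j$. The leg $T_0$ joins $d_0$ to $d_n$, and $B_0$ joins $a_0$ to $a_n$.

Now exchange $w$ and $z$, so that legs and strands trade places. In the new diagram $a_j$ plays the role of $T_j$, and $d_j$ plays that of $B_j$. The old legs
\[
\{B_1,\dots,B_n\},\qquad\{T_n,\dots,T_1\},\qquad\{T_0,B_0\}
\]
are the new $a$-strands, $d$-strands, and $r$-strands, and these groups occur in counterclockwise order. So the new diagram is again a separation of $\Gamma_n$. By Lemma~\ref{lem:sep}, our Lagrangian corresponds to some $L'\in\LL(\Gamma_n)$.

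By Lemma~\ref{lem:cross} there is a fiber with label $h_{n-1}$ which is disjoint from $(L')^\flat$. By Lemma~\ref{lem:straight}(1) we may isotope $L'$ so that it misses a plane $\C\times\{x\}$, where $x$ has label $h_{n-1}$ with respect to the strands. A compactly supported isotopy of the second factor moves $x$ to $0$. Separate the strands of $L'$ and exchange the coordinates back. We obtain a Lagrangian which is disjoint from $K$ and is isotopic to the separation of $L$.

The label $h_{n-1}$ tells us which side of each $\beta_l$ does \emph{not} contain $0$:
\begin{itemize}
\item for $T_j$ and $B_j$ with $1\le j<n$, the side containing the sector between $a_0$ and $d_0$;
\item for $T_n$ and $B_n$, the side containing the sector between $d_n$ and $a_n$;
\item for $T_0$, the side containing $d_1$, and for $B_0$, the side containing $a_1$.
\end{itemize}
In each case this side contains none of the pages which come from the third page of $\Gamma_n$.

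By Proposition~\ref{prop:ends} we can make the lines $c_s$ disjoint as required by $\Gamma_n$, keeping the $\beta_l$ fixed and staying disjoint from $K$. Now bend back. All the $\beta_l$ become short, and the result is isotopic to $L$ by Lemma~\ref{lem:sep}.
\end{proof}

\subsection{The dual graph}

\begin{lemma}\label{lem:windows}
Let $L$ be as in Proposition~\ref{prop:K}. After an isotopy which is disjoint from $K$ and fixes the $\beta_l$, there are disjoint windows $U_e$, one for each interior edge $e$ of $\Delta$, such that the slit $\beta_e$ of $U_e$ joins the two strands carried by $e$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:arc} and Lemma~\ref{lem:straight}(1), we may assume that $L$ meets a plane $\C\times\{x_e\}$ exactly in a line $\beta_e$ joining these strands. Since $L$ is Lagrangian, along $\beta_e$ we have $TL=T\beta_e\oplus\xi$ for a field $\xi$ of real one-dimensional subspaces of $\C_z$. The field $\xi$ is constant on each end of $\beta_e$.

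Consider a $K$-admissible Hamiltonian $g(w)\,b(|z-x_e|^2)$, where $b$ has small support and $b(t)=t/2$ near $0$. Its flow fixes the plane pointwise and rotates the normal direction by the angle $g(w)$. We use it to make $\xi$ constant.

Near $\beta_e$, the surface $L$ is now the graph of an exact form $d\psi$ over $\beta_e\times I$, where $I$ is a segment through $x_e$ with coordinate $v$. We have $\psi=O(v^3)$, and $\psi$ depends only on $v$ over each end of $\beta_e$. Cutting $\psi$ off near $v=0$ is a $C^2$-small change which creates the window.
\end{proof}

We now apply Section~\ref{sec:fol} again, this time with these windows, and fix $J\in\JJ_\tau$. A \emph{face} is a component of $\C-\pi(L^\flat)$. A point $x$ is \emph{clear} if $F_x\cap N'=\varnothing$. For $x\notin\pi(L^\flat)$, let $u(x)\in H^1(L;\Z)$ be the class which assigns to a loop the winding number of its image under $\pi$ around $x$.

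\begin{lemma}\label{lem:indep}
If $x_1,\dots,x_m$ are clear points in distinct bounded faces, then $u(x_1),\dots,u(x_m)$ are linearly independent.
\end{lemma}

\begin{proof}
Suppose that $\sum m_iu(x_i)=0$ with $m_i\in\Z$, and let $\Phi(x)=\prod(x-x_i)^{m_i}$. The function $\Phi\circ\pi$ is defined and nonzero on $N'$, and $N'$ deformation retracts onto $L^\flat$. So $\Phi\circ\pi$ has a continuous logarithm on $N'$. This logarithm is constant on each component of $F\cap N'$. By (F1) it is therefore constant on $F\cap L^\flat$, for every fiber $F$.

Since $\pi|_{L^\flat}$ is proper, the logarithm descends to a continuous logarithm of $\Phi$ on $\pi(L^\flat)$. The $x_i$ lie in distinct bounded components of the complement of the compact set $\pi(L^\flat)\cap\{|x|\le R\}$. By the Borsuk--Eilenberg theorem \cite[Chapter IV]{Bu}, the existence of the logarithm forces $m_i=0$ for all $i$.
\end{proof}

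\begin{prop}\label{prop:graph}
There is an orientation-preserving embedding of the disk $\Delta$ in $\C$ with the following properties.
\begin{enumerate}
\item The boundary of $\Delta$ is a large circle, and each vertex lies in a face with the corresponding label.
\item Each edge meets $\pi(L^\flat)$ in a single point, transversely. This point is the center of $U_e$ for an interior edge $e$, and it lies on the corresponding leg for a boundary edge.
\item If $x_j$ is the image of $h_j$, then the classes $u_j=u(x_j)$, $1\le j\le n-1$, form a basis of $H^1(L;\R)$.
\end{enumerate}
\end{prop}

\begin{proof}
Each of the two halves of $U_e$ lies in a face and contains clear points. By Lemma~\ref{lem:label} their labels are the endpoints of $e$. The unbounded faces correspond to the sectors between the legs, and so to the boundary vertices of $\Delta$. Hence each of $h_1,\dots,h_{n-1}$ is the label of a bounded face containing a clear point.

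Since $b_1(L)=n-1$, Lemma~\ref{lem:indep} shows that no other bounded face contains a clear point. Thus for each label there is exactly one face with that label which contains a clear point. It also shows that (3) holds.

Put a vertex in each of these faces, with the boundary vertices on a large circle. Inside each face, join the vertex by disjoint arcs to the adjacent windows. This embeds the $1$-skeleton of $\Delta$. After coning off the boundary, it is the $1$-skeleton of a simplicial triangulation of the sphere. Such a graph has a unique embedding in the sphere up to homeomorphism, by Whitney's theorem. So the embedding extends over the triangles. It preserves orientation because it does so on the boundary.
\end{proof}

\subsection{The dimer configuration}

Each edge $e$ of $\Delta$ now has a line $\beta_e\subset\C_w-\{0\}$, where $\beta_e=\beta_l$ if $e$ corresponds to the leg $l$. We call $e$ short or long accordingly. All boundary edges are short. Let $\kappa\in H^1(L;\Z)$ be the winding number of $w$ around $0$, and put $u_0=u_n=0$.

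\begin{prop}\label{prop:dimer}
There is $k\in\{0,\dots,n-1\}$ such that the edges $t_kh_k$, $b_kh_k$, $t_kh_{k+1}$, $b_kh_{k+1}$ are short and
\begin{equation}\label{eq:flux}
\kappa+u_k+u_{k+1}=0.
\end{equation}
\end{prop}

\begin{proof}
The image under $\pi$ of a strand of $L^\flat$ is an embedded line. It crosses exactly the edges which carry that strand, once each. In a triangle of $\Delta$, any two edges carry a common strand, which therefore runs inside the triangle from one edge to the other.

So the three slits of a triangle and three segments of strands form a loop in $L^\flat$. Its projection lies in the triangle minus its vertices. All the $u_j$ vanish on this loop, and hence so does $\kappa$. Since $w$ is constant along the strands, the three angles $\int_{\beta_e}d\arg w$ add up to zero. Therefore \emph{each triangle has exactly one long edge}. In other words, the long edges form a dimer configuration on the graph dual to $\Delta$.

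The upper row of $\Delta$ is a chain of triangles $X_0,Y_1,X_1,\dots,Y_{n-1},X_{n-1}$, where $X_j=t_jh_jh_{j+1}$ and $Y_j=t_{j-1}t_jh_j$. The long edge of $Y_j$ is shared with $X_{j-1}$ or with $X_j$. This accounts for all the $X_j$ except one, say $X_k$. It follows that $h_kh_{k+1}$ is long and that no other edge $h_jh_{j+1}$ is long. The lower row therefore singles out the same $k$. The four edges in the statement are short, since they share a triangle with $h_kh_{k+1}$.

Let $m_j$ be the number of long edges at the interior vertex $h_j$. The triangle $Y_j$ contributes one, and so does its mirror image in the lower row. Hence $m_j=3$ for $j\in\{k,k+1\}$, and $m_j=2$ otherwise.

The six slits at $h_j$ and six segments of strands form a loop $\ell_j$ in $L^\flat$, whose projection runs once counterclockwise around $x_j$ through the six adjacent triangles. Thus $u_i(\ell_j)=\delta_{ij}$. The loop visits the strands in the cyclic order
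\[
a_j,\ d_j,\ r_+,\ a_{j-1},\ d_{j-1},\ r_-,
\]
so it traverses each slit from one page to the next page in counterclockwise order. Therefore
\[
\kappa(\ell_j)=\frac1{2\pi}\Bigl(6\cdot\frac{2\pi}3-2\pi m_j\Bigr)=2-m_j.
\]
Since the $u_j$ form a basis, this gives \eqref{eq:flux}.
\end{proof}

\section{Cutting and gluing}\label{sec:cut}

In this section we prove Theorem~\ref{thm:rec}. Let $\gamma\subset\C_z$ be a line whose ends are not legs. We say that $L\in\LL(\Gamma)$ is \emph{split along $\gamma$} if $z(L)$ meets $\gamma$ in exactly two points, these points are centers of windows, and the arcs $I$ of the windows are transverse to $\gamma$.

A \emph{standard pair} consists of two short lines, $\beta_{dr}$ from $P_d$ to $P_r$ and $\beta_{ra}$ from $P_r$ to $P_a$, each contained in the closed sector of angle $\frac{2\pi}3$ between its pages. The two lines meet only along $P_r$.

\subsection{Making room}

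\begin{prop}\label{prop:split}
Let $n\ge2$. Every $L\in\LL(\Gamma_n)$ is isotopic to a Lagrangian with the following properties, for some $k\in\{0,\dots,n-1\}$.
\begin{enumerate}
\item If $k\ge1$, it is split along a line $\gamma_k$ which crosses the strands $d_k,r_+$ in one window and $a_k,r_-$ in the other.
\item If $k\le n-2$, it is split along a line $\gamma_{k+1}$ which crosses the strands $a_k,r_+$ in one window and $d_k,r_-$ in the other.
\item These lines are disjoint and run from the sector $b_k$ to the sector $t_k$. The slits along each of them form a standard pair.
\end{enumerate}
Given finitely many Lagrangians, we can use the same standard pair for all the lines of all of them.
\end{prop}

\begin{proof}
Arrange $L$ as in Section~\ref{sec:dimer}, and take $k$ from Proposition~\ref{prop:dimer}. In what follows $j$ ranges over $\{k,k+1\}\cap\{1,\dots,n-1\}$.

\smallskip\noindent\emph{Step 1: Straightening.}
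Let $\gamma_j$ be the path $b_kh_jt_k$ in the embedded graph $\Delta$, smoothed and extended to infinity in the unbounded faces. If there are two such lines, push them apart in those faces. Replace $L$ by its preimage under the isotopy of Lemma~\ref{lem:straight}(2).

Now $L$ is disjoint from $K$ and is split along each $\gamma_j$. The slits are still short, and $x_j\in\gamma_j$ lies between the two windows. Linking numbers are preserved by the isotopy. So \eqref{eq:flux} holds with $u_j$ the winding number of $z$ around $x_j$.

Fix a standard pair. Each of the slits $\beta_e$ on the lines $\gamma_j$ is isotopic in $\C_w-\{0\}$, with fixed ends, to the corresponding member of the pair. This isotopy is generated by a Hamiltonian $G_{e,t}(w)$. We may take $G_{e,t}$ to vanish near $0$, and for large $|w|$ to depend only on $\arg w$ and to be constant near each page. In particular it is bounded.

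\smallskip\noindent\emph{Step 2: Exact inflation.}
Let $\eta\ge0$ be a rotation-invariant $2$-form of total integral $1$ on $\C_w$, supported in a disk around $0$ which misses $w(L)$, the standard pair, and the supports of the $G_{e,t}$. Let $Q_j\cong[-1,1]^2$ be a small coordinate square around $x_j$ with $\gamma_j\cap Q_j=\{0\}\times[-1,1]$. Let $\eta_j\geq0$ be a $2$-form of total integral $1$ on $\C_z$ which is positive on $Q_j$ and whose compact support is a small disk disjoint from $z(L)$. For $s\ge0$ put
\[
\omega_s=\omega+s\Bigl(\eta+\sum_j\eta_j\Bigr).
\]
The surface $L$ is Lagrangian for $\omega_s$. The periods on $L$ of a primitive of $\omega_s$ are $s(\kappa+u_k+u_{k+1})$, and they vanish by \eqref{eq:flux}. So $L$ is exact for every $\omega_s$.

Identify $(\C^2,\omega_s)$ with $(\C^2,\omega)$, smoothly in $s$, by a product of two maps which preserve each ray near infinity. The first map can be taken to be radial, so that it takes standard pairs to standard pairs. The images of $L$ form an isotopy in $\LL(\Gamma_n)$. We may therefore work with $\omega_s$ for any large $s$.

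\smallskip\noindent\emph{Step 3: Moving the slits.}
The point $x_j$ divides $\gamma_j$ into two halves, each passing through one window $U_e$. For each half choose $\chi_e\colon\C_z\to[0,1]$ with bounded gradient such that:
\begin{itemize}
\item $\chi_e$ is supported in a thin neighborhood of the union of this half and the adjacent half of $Q_j$, and the supports for different $e$ are disjoint;
\item $\chi_e=1$ near the part of this half outside the interior of $Q_j$;
\item on $Q_j$, the function $\chi_e$ depends only on the second coordinate.
\end{itemize}
Apply the time-one map of the admissible Hamiltonian $\sum_e\chi_e(z)G_{e,t}(w)$ with respect to $\omega_s$. Near the center of $U_e$ it fixes $z$ and moves the slit to its standard position.

No new point of $L$ arrives over $\gamma_j$. Indeed, the $z$-coordinate of a point moves only if $d\chi_e\ne0$ there, and it then moves along a regular level curve of $\chi_e$. Such a curve meets $\gamma_j$ only inside $Q_j$, where it is horizontal. So a point of $L$ would have to cross half of $Q_j$ to reach $\gamma_j$. But its speed in $Q_j$ is $O(1/s)$, because the $G_{e,t}$ are bounded independently of $s$. This proves (1)--(3) for large $s$.

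For finitely many Lagrangians we use the same standard pair, the same $\eta$, and the same $s$.
\end{proof}

\subsection{Gluing}

Suppose that $L\in\LL(\Gamma)$ is split along $\gamma$. Write $z=v+iy$. Fix directions for the legs such that the two sectors containing the ends of $\gamma$ contain the vertical rays. After an area-preserving isotopy of $\C_z$, we may assume that $\gamma=\{v=0\}$, and that near $\gamma$
\[
L=(\beta^+\times\{y=1\})\cup(\beta^-\times\{y=-1\}).
\]
Extend the two segments $\{y=\pm1\}$ to fixed disjoint graphs $I^\pm$ over $\{v\ge0\}$ which end in rays. The \emph{left piece} of $L$ is
\[
L^{\rm left}=(L\cap\{v\le0\})\cup(\beta^+\times I^+)\cup(\beta^-\times I^-).
\]
It is an exact Lagrangian with product ends, and its diagram has two new legs. The \emph{right piece} is defined symmetrically.

\begin{lemma}\label{lem:glue}
Let $L_0,L_1\in\LL(\Gamma)$ be split along $\{v=0\}$ in this way, where $\Gamma$ has pages $P_a,P_d,P_r$. Suppose that:
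\begin{itemize}
\item $L_0$ and $L_1$ have the same slits $\beta^\pm$, joining the same strands, and the slits form a standard pair;
\item the only strands on $P_r$ are the two which cross $\{v=0\}$.
\end{itemize}
If the left pieces are isotopic and the right pieces are isotopic, then $L_0$ and $L_1$ are isotopic.
\end{lemma}

\begin{proof}
We first make the two slits disjoint. Separate the two strands on $P_r$, bending the end of $\beta_{dr}$ toward $P_d$ and the end of $\beta_{ra}$ toward $P_a$. The slits now overlap in a compact subset of $P_r$. Remove the overlap by pushing $\beta_{dr}$ slightly toward $P_d$. This is done by a small admissible Hamiltonian $\chi(z)G(w)$, where $\chi=1$ near the center of the corresponding window.

We make the same modification to $L_0$ and $L_1$. They remain split during the push, so their pieces remain isotopic. By Lemma~\ref{lem:sep} it suffices to show that the modified Lagrangians are isotopic. We may thus assume that $\beta^+\cap\beta^-=\varnothing$ and that the four strands which cross $\{v=0\}$ have distinct pages.

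By Proposition~\ref{prop:ends} there are isotopies $L_t^{\rm left}$ and $L_t^{\rm right}$ between the pieces along which the lines $\beta^\pm$ of the new legs are fixed. For large $D$, the part of $L_t^{\rm left}$ in $\{v\ge D\}$ is $\bigcup_\pm\beta^\pm\times I^\pm$ for all $t$, and similarly on the right. Translate $L^{\rm left}_t\cap\{v\le D\}$ to the left and $L^{\rm right}_t\cap\{v\ge-D\}$ to the right, until there is a gap between them. Far from the origin, bend the translated legs back onto their rays. Join the two parts across the gap by
\[
(\beta^+\times A_t^+)\cup(\beta^-\times A_t^-),
\]
where $A^\pm_t$ are graphs over the $v$-axis. The graphs are allowed to cross. Since $\beta^+\cap\beta^-=\varnothing$, the result is still an embedded Lagrangian with product ends of the required type.

Choose primitives on the pieces which depend smoothly on $t$, and which come from primitives on $L_0$ and $L_1$ for $t=0,1$. These primitives extend across the gap exactly when the integrals $\int_{A^\pm_t}y\,dv$ take prescribed values. The set of graphs satisfying this condition is nonempty and convex. So we obtain an isotopy of glued exact Lagrangians.

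For $t=0,1$ the glued Lagrangian is $L_t$ with a neck inserted along $\{v=0\}$. The neck is the product of the slits with two graphs which satisfy the same kind of integral condition. By convexity we can shrink the length of the neck to zero while keeping this condition. This gives an isotopy to $L_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
By Proposition~\ref{prop:ends} and Lemma~\ref{lem:type}, each of $\LL(\Gamma_m)$ and $\LL(\Gamma_m')$ has $f_m$ isotopy classes, for every $m\ge1$. We may assume that $m_0=\sum_{k=0}^{n-1}f_kf_{n-1-k}$ is finite.

Take any $m_0+1$ elements of $\LL(\Gamma_n)$ and apply Proposition~\ref{prop:split} to them. Cut each one along $\gamma_k$ if $k\ge1$, and then cut the part on the right along $\gamma_{k+1}$ if $k\le n-2$. This produces:
\begin{itemize}
\item a left piece with diagram $\Gamma_k'$, if $k\ge1$;
\item a middle piece with strands $a_k,d_k,r_+,r_-$ and diagram $\Gamma_1$;
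\item a right piece whose diagram is $\Gamma'_{n-1-k}$ rotated by $\pi$ in $\C_z$, if $k\le n-2$.
\end{itemize}
The middle piece has only one isotopy class, since $f_1=1$. So there are at most $m_0$ possibilities for $k$ together with the isotopy classes of the pieces. Hence two of our Lagrangians have the same $k$ and isotopic pieces. Applying Lemma~\ref{lem:glue} first along $\gamma_{k+1}$ and then along $\gamma_k$, we conclude that they are isotopic. Therefore $f_n\le m_0$.
\end{proof}

\subsection{Further questions}

The argument does not settle the ADE conjecture in types $D$ and $E$. Much of Section~\ref{sec:fol} uses only that the diagram has three pages. The sign pattern in \eqref{eq:flux}, on the other hand, depends on the shape of $\Delta$. On a larger triangulated disk an interior vertex can have fewer than two long edges, and a single plane $K$ then need not give an exact inflation.

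\begin{q}
For the links of types $D$ and $E$, can one find several symplectic planes disjoint from a given filling which together give an exact inflation?
\end{q}

\begin{q}
Is every exact Lagrangian filling of a Legendrian link with a three-page diagram decomposable?
\end{q}

\begin{thebibliography}{STWZ}

\bibitem[AS]{AS} M.~Abouzaid and P.~Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. \textbf{14} (2010).

\bibitem[BGL]{BGL} S.~Blackwell, D.~Gay, and P.~Lambert-Cole, \emph{Constructing Lagrangians from triple grid diagrams}, arXiv:2306.16404.

\bibitem[Bu]{Bu} R.~Burckel, \emph{An introduction to classical complex analysis}, Vol.~1, Birkh\"auser, 1979.

\bibitem[Ca1]{Ca1} R.~Casals, \emph{Lagrangian skeleta and plane curve singularities}, arXiv:2009.06737.

\bibitem[Ca2]{Ca2} R.~Casals, \emph{Algebraic and geometric aspects of Demazure weaves}, arXiv:2611.17155.

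\bibitem[CG]{CG} R.~Casals and H.~Gao, \emph{Infinitely many Lagrangian fillings}, Ann. of Math. \textbf{195} (2022).

\bibitem[Cha]{Cha} B.~Chantraine, \emph{Lagrangian concordance of Legendrian knots}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem[CE]{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc., 2012.

\bibitem[CD]{CD} L.~C\^ot\'e and G.~Dimitroglou Rizell, \emph{Symplectic rigidity of fibers in cotangent bundles of open Riemann surfaces}, arXiv:2004.04233.

\bibitem[DR]{DR} G.~Dimitroglou Rizell, \emph{The classification of Lagrangians nearby the Whitney immersion}, arXiv:1712.01182.

\bibitem[DGI]{DGI} G.~Dimitroglou Rizell, E.~Goodman, and A.~Ivrii, \emph{Lagrangian isotopy of tori in $S^2\times S^2$ and $\C P^2$}, Geom. Funct. Anal. \textbf{26} (2016).

\bibitem[DG]{DG} F.~Ding and H.~Geiges, \emph{Legendrian knots and links classified by classical invariants}, arXiv:math/0503033.

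\bibitem[Dy]{Dy} I.~Dynnikov, \emph{Three-page approach to knot theory. Encoding and local moves}, Funct. Anal. Appl. \textbf{33} (1999).

\bibitem[EHK]{EHK} T.~Ekholm, K.~Honda, and T.~K\'alm\'an, \emph{Legendrian knots and exact Lagrangian cobordisms}, J. Eur. Math. Soc. \textbf{18} (2016); arXiv:1212.1519.

\bibitem[EF]{EF} Y.~Eliashberg and M.~Fraser, \emph{Topologically trivial Legendrian knots}, J. Symplectic Geom. \textbf{7} (2009).

\bibitem[EP]{EP} Y.~Eliashberg and L.~Polterovich, \emph{Local Lagrangian $2$-knots are trivial}, Ann. of Math. \textbf{144} (1996).

\bibitem[EH]{EH} J.~Etnyre and K.~Honda, \emph{Knots and contact geometry I: Torus knots and the figure eight knot}, J. Symplectic Geom. \textbf{1} (2001).

\bibitem[Gr]{Gr} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985).

\bibitem[Ho]{Ho} H.~Hofer, \emph{Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three}, Invent. Math. \textbf{114} (1993).

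\bibitem[HWZ]{HWZ} H.~Hofer, K.~Wysocki, and E.~Zehnder, \emph{Properties of pseudoholomorphic curves in symplectisations I: Asymptotics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{13} (1996).

\bibitem[LM]{LM} F.~Lalonde and D.~McDuff, \emph{The classification of ruled symplectic $4$-manifolds}, Math. Res. Lett. \textbf{3} (1996).

\bibitem[Mc1]{Mc1} D.~McDuff, \emph{The structure of rational and ruled symplectic $4$-manifolds}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[Mc2]{Mc2} D.~McDuff, \emph{The local behaviour of holomorphic curves in almost complex $4$-manifolds}, J. Differential Geom. \textbf{34} (1991).

\bibitem[Pan]{Pan} Y.~Pan, \emph{Exact Lagrangian fillings of Legendrian $(2,n)$ torus links}, Pacific J. Math. \textbf{289} (2017); arXiv:1607.03167.

\bibitem[STWZ]{STWZ} V.~Shende, D.~Treumann, H.~Williams, and E.~Zaslow, \emph{Cluster varieties from Legendrian knots}, Duke Math. J. \textbf{168} (2019).

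\bibitem[Si]{Si} R.~Siefring, \emph{Intersection theory of punctured pseudoholomorphic curves}, Geom. Topol. \textbf{15} (2011).

\bibitem[Th]{Th} B.~Thomson, \emph{The Legendrian Hopf link has exactly two Lagrangian fillings}, arXiv:2506.15111.

\bibitem[We]{We} C.~Wendl, \emph{Lectures on symplectic field theory}, arXiv:1612.01009.

\end{thebibliography}

\end{document}
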